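\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\Ac}{\mathcal A_\circ}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Sc}{\mathcal S_{\mathrm c}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\hor}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Diff}{\mathrm{Diff}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

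\title{Unbounded curvature on the event horizon of vacuum black holes settling down to extremal Myers--Perry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth, asymptotically flat solutions of the $4+1$ dimensional Einstein vacuum equations with the following properties: i) they arise from arbitrarily small smooth perturbations of characteristic data for an extremal Myers--Perry black hole; ii) they converge to that black hole in $C^1$, up to and including the event horizon; iii) their curvature grows like $v^{1/2}$ along the event horizon, where $v$ is advanced time. Thus the horizon instability of rotating extremal black holes can produce unbounded curvature in the full nonlinear vacuum theory. The proof has two steps: 1) we match expansions at the horizon, in the spatially compact region and at timelike infinity, obtaining a solution up to rapidly decaying errors; 2) we remove the errors by evolving sideways from a timelike hypersurface. The solutions are $SU(2)$ invariant, and no stability result for the background is used.
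\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Einstein vacuum equations
\begin{equation}\label{eq:EVE}
\mathrm{Ric}(g)=0
\end{equation}
in $4+1$ dimensions, near the extremal Myers--Perry black hole $g_0$ with equal angular momenta \cite{MP86}. Linear theory predicts that a perturbation of a rotating extremal black hole can decay while the tidal forces on the event horizon grow without bound. The problem addressed here is whether this happens for actual solutions:
\begin{quote}
\emph{Is there a smooth, asymptotically flat vacuum spacetime which settles down to a stationary black hole, but whose curvature is unbounded along its event horizon?}
\end{quote}
To our knowledge, no example was known in any dimension. We give examples in dimension $4+1$.

Our spacetimes are foliated by three-spheres $S$, the orbits of an isometric $SU(2)$ action. Let $n$ be the ingoing null normal of $S$, normalised to have expansion $-1$. The \emph{tidal curvature}
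\begin{equation}\label{eq:tidal}
\mathcal R:=\big|\mathrm{Riem}(\cdot,n,\cdot,n)|_{TS}\big|
\end{equation}
involves no choice of coordinates or frame. For $g_0$ it is constant along the horizon.

\begin{theorem}[Rough version]\label{thm:rough}
For every small $\eps>0$ there is a smooth, asymptotically flat black hole solution $g_\eps$ of \eqref{eq:EVE}, arising from characteristic data that are $O(\eps)$ close to those of $g_0$ in every $C^k$ norm, such that
\begin{enumerate}
\item $g_\eps$ converges to $g_0$ at late times in $C^1$, up to and including the event horizon $\hor$, and in $C^\infty$ away from it;
\item $g_\eps$ is smooth across $\hor$, and $\mathcal R|_\hor\sim\eps v^{1/2}$ as $v\to\infty$.
\end{enumerate}
\end{theorem}

Here and below $f\sim f'$ means that $f\lesssim f'\lesssim f$.

\paragraph{Overview:} Section \ref{sec:motivation} compares Theorem \ref{thm:rough} with earlier work, Section \ref{sec:results} gives its precise form, and Section \ref{sec:ideas} describes the proof.

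\subsection{Motivation}\label{sec:motivation}

\subsubsection{The linear instability}
Aretakis \cite{Are15} proved that transversal derivatives of scalar waves grow along extremal horizons. The mechanism extends to linearised gravity on extremal Kerr \cite{LR12}, on five-dimensional extremal Myers--Perry \cite{Mur13} and on extremal Reissner--Nordstr\"om \cite{Ape23}. In the results based on his conservation laws, the quantities shown to grow are derivatives of curvature.

Perturbations which break axisymmetry behave worse. The frequency space analysis of Casals--Gralla--Zimmerman \cite{CGZ16} predicts that the linearised curvature itself grows on the extremal Kerr horizon. Gajic has established such enhanced instabilities for scalar waves on extremal Kerr \cite{Gaj23} and for charged scalar fields \cite{Gaj26}.

\subsubsection{The nonlinear problem}
Lucietti and Reall \cite{LR12} asked what becomes of the instability in the nonlinear theory. A conjecture of Dafermos, recorded in \cite{MRT13}, says that it never ends for suitable non-generic data; see also \cite{Daf25}. The closest results are the following.
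\begin{itemize}
\item Angelopoulos--Kehle--Unger \cite{AKU24,AKU26} proved codimension-one stability of extremal Reissner--Nordstr\"om, together with the Aretakis instability, in the spherically symmetric Einstein--Maxwell--neutral scalar field model. There the instability is carried by the matter field, and growth first occurs for a derivative of the Ricci tensor.
\item Gelles--Pretorius \cite{GP26} found numerically that a charged scalar field produces extremal horizons along which the energy density diverges. See \cite{FF25} for growing tidal forces on a planar extremal horizon.
\item In vacuum, the scattering construction of Dafermos--Holzegel--Rodnianski \cite{DHR24} gives dynamical black holes which converge exponentially fast. Crump--Gadioux--Reall--Santos \cite{CGRS26} constructed numerically solutions which become exactly extremal Myers--Perry in finite time. No horizon instability is active in either case.
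\end{itemize}
Theorem \ref{thm:rough} needs no matter, and it is the curvature itself which blows up.

\subsection{Main result and proof ideas}\label{sec:results}

We use the $SU(2)\times\mathbb Z_4$ symmetry class of \cite{CGRS26}, which adds rotation to those of \cite{BCS05,DH06}. Let $\sigma_i$ be the standard left-invariant forms on $S^3$ and $\sigma_\pm=\sigma_1\pm i\sigma_2$. Consider
\begin{equation}\label{eq:metric}
g=X^{-2/3}N(\dd x-F\dd v)\dd v+\tfrac14X^{2/3}e^{B}\Big[\sqrt{1+|\Phi|^2}\,\sigma_+\sigma_-+\re(\bar\Phi\sigma_+^2)+e^{-3B}\big(\sigma_3+\tfrac12a\big)^2\Big].
\end{equation}
Here $X,N>0$, $F,B\in\mathbb R$ and $\Phi\in\mathbb C$ are functions of $(v,x)$, and $a$ is a real one-form in these variables. The orbits have volume $2\pi^2X$. The field $\Phi$ describes the gravitational waves which break the rotational symmetry. The null directions of the quotient are
\[
Y=\p_x|_v,\qquad L=T+FY,\qquad\text{where } T=\p_v|_x .
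\]

Put $R=r^2=1+x$. In a corotating frame, the extremal Myers--Perry metric with horizon $\{x=0\}$ is
\begin{equation}\label{eq:bg}
\begin{gathered}
X_0=\sqrt{R(R^2+1)},\quad N_0=\frac{\sqrt2R}{X_0^{1/3}},\quad F_0=\frac{\sqrt2x^2}{X_0},\quad e^{B_0}=\frac R{X_0^{2/3}},\quad \Phi_0=0,\\
a_0=q\,\dd\tau,\qquad q=4\,\frac{R^2-1}{R^2+1}.
\end{gathered}
\end{equation}
The function $\tau$ is defined as follows. Fix a smooth non-increasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and write $\bar\chi=1-\chi$. Set
\[
y(x)=\int_1^x\frac{\dd x'}{F_0},\qquad H(x)=\bar\chi(x/2)\,y(x),\qquad \tau=v-H(x).
\]
Thus $\tau$ is advanced time for $x\le2$ and retarded time for $x\ge4$. From now on $\p_\tau,\p_x$ refer to the coordinates $(\tau,x)$, and a prime denotes $\dd/\dd x$.

Let $\rho=(x+\tau^{-1})/(1+x)$. We write $\A$ for the space of smooth functions which stay bounded under any number of applications of
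\begin{equation}\label{eq:fields}
\tau\p_\tau,\qquad (x+\tau^{-1})\p_x .
\end{equation}
These functions are smooth across $x=0$ and conormal at null infinity. The notation $f\in\eps w\A$ means that $f/(\eps w)$ is bounded in $\A$ uniformly in $\eps$.

\begin{theorem}[Nonlinear horizon instability]\label{thm:main}
For all small $\eps>0$ there is a smooth solution of \eqref{eq:EVE} of the form \eqref{eq:metric}, with $a=a_0+\alpha\,\dd v$, and with the following properties. It is defined on the region $\D\subset\{v\ge2\}$ between two integral curves of $L$: the curve $C$ through $(v,x)=(2,1)$, and a curve $\hor=\{x=x_\hor(v)\}$ with $|x_\hor|\le\eps v^{-7/4}$.
\begin{enumerate}
\item The solution extends smoothly across $\hor$, and the generators of $\hor$ are future complete. Every other integral curve of $L$ in $\D$ reaches $r=\infty$, and the Hawking mass has a finite limit along it. Null infinity is future complete and $\hor$ is the event horizon.
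\item On $\D$,
\begin{equation}\label{eq:decay}
\begin{aligned}
\Phi&\in\eps\tau^{-2}\rho^{-1/2}r^{-3/2}\A,& B-B_0&\in\eps\tau^{-11/4}r^{-3/2}\A,& \alpha&\in\eps\tau^{-11/4}r^{-2}\A,\\
F-F_0&\in\eps\tau^{-11/4}r^{-1}\A,& \log(N/N_0)&\in\eps\tau^{-11/4}\rho^{-1}\A,& \log(X/X_0)&\in\eps\tau^{-\infty}r^{-1}\A.
\end{aligned}
\end{equation}
\item For each $k\ge0$ there is $v_k$ such that, along $\hor$,
\begin{equation}\label{eq:growth}
|Y^k\Phi|\sim_k\eps v^{k-3/2}\quad(v\ge v_k),\qquad c\,\eps v^{1/2}-c^{-1}\le\mathcal R\le c^{-1}(\eps v^{1/2}+1).
\end{equation}
The constants $v_k$ and $c>0$ do not depend on $\eps$.
\end{enumerate}
\end{theorem}

Restricting \eqref{eq:decay} to $C$ and $\{v=2\}$ gives the smallness of the data. Near $\hor$, \eqref{eq:decay} shows that $g-g_0$ is $O(\eps v^{-3/2})$ in $C^0$ and $O(\eps v^{-1/2})$ in $C^1$. So Theorem \ref{thm:main} implies Theorem \ref{thm:rough}.

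\begin{remark}[No oscillating incoming wave]
In a non-rotating frame $\Phi$ oscillates at the superradiant threshold frequency. The data on $C$ are conormal, so they contain no slowly decaying incoming wave of this frequency which could drive the growth. Arranging this is the main matching condition.
\end{remark}

\begin{remark}[Visibility]
The lower bound for $\mathcal R$ also holds on $\{vx=c'\}$ for small $c'>0$. At late times this curve lies outside the black hole, so arbitrarily large tidal curvature is visible from null infinity.
\end{remark}

\begin{remark}[Scope]
As in \cite{AKU24}, the data are characteristic; we do not form the black hole in collapse. The solutions are not generic. The near-horizon model also has a solution with curvature of size $v^{3/2}$, namely $E_0$ in Lemma \ref{lem:hom}, and our iteration does not apply to it. We use its time derivative. We prove nothing about extremal Kerr in $3+1$ dimensions.
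\end{remark}

\subsection{Ideas of the proof}\label{sec:ideas}

The strategy is that of Angelopoulos--Kadar \cite{AK26}, who treat scalar waves on fixed extremal Reissner--Nordstr\"om backgrounds by methods of geometric singular analysis \cite{Hin23}. They invert model operators in turn at the near-horizon face $\mathcal F$ ($\tau x$ bounded), the spatially compact face $\mathcal K$ ($x$ fixed) and timelike infinity $i^+$ ($r\sim\tau$). This gives an ansatz which is smooth at the horizon and has rapidly decaying error. Extremality then allows them to remove the error. Both steps need changes here.

\paragraph{The ansatz}
The field $\Phi$ is charged with respect to $a$. Its two exponents at $\mathcal F\cap\mathcal K$ have equal real parts, so no choice of weights decouples the two faces. Instead, the outgoing solution at $\mathcal K$, which is a Hankel function, imposes a boundary condition on the problem at $\mathcal F$. We solve that problem by a Laplace transform. The resulting denominator is familiar from the heuristic analysis of extremal Kerr \cite{TP74,CGZ16}. The other metric components reduce to transport equations and one wave equation with a positive potential, as in \cite{MS08}. The nonlinear terms gain decay at each order, although $Y^2\Phi$ grows.

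\paragraph{The correction}
Superradiance rules out the positive energy used in \cite{AK26}. However, the reduced equations are $1+1$ dimensional, so we can use the classical device of exchanging space and time. We evolve from the timelike curve $\Gamma=\{x=1\}$, whose sideways domain of dependence is all of $\D$. Because there is no redshift, this evolution loses only powers of $\tau$, which the rapid decay of the error absorbs.

\paragraph{Overview:} Section \ref{sec:setup} contains the equations and function spaces, and Section \ref{sec:map} the linearised operators. The ansatz is built in Section \ref{sec:ansatz}. We prove the sideways estimate in Section \ref{sec:side} and Theorem \ref{thm:main} in Section \ref{sec:exact}.

\section{Geometric and analytic setup}\label{sec:setup}

\subsection{The reduced equations}

Let $D\Phi=\dd\Phi+ia\Phi$, and let $J$ be the angular momentum function, defined by \eqref{eq:Ea} below. Set
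\begin{align*}
V&=X^{-1/3}\Big(2e^{-B}\sqrt{1+|\Phi|^2}-2e^{2B}|\Phi|^2-\tfrac12e^{-4B}-2e^{2B}J^2/X^2\Big),\\
M&=X^{-1/3}\Big(2e^{-B}\sqrt{1+|\Phi|^2}-4e^{2B}(1+|\Phi|^2)\Big),\\
h(\xi,\xi')&=\re(\xi\bar\xi')-\frac{\re(\bar\Phi\xi)\re(\bar\Phi\xi')}{1+|\Phi|^2},\qquad G(Z,Z')=\tfrac32ZB\,Z'B+\tfrac12h(D_Z\Phi,D_{Z'}\Phi).
\end{align*}
Subscripts on $V$ denote partial derivatives. In local double null coordinates $(u,v)$ we have $\p_v=L$ and $\p_u=x_uY$. Put $W=-x_uN$. Then the quantities $r,\Omega^2,\mathcal A$ of \cite{CGRS26} are our $X^{1/3}$, $X^{-2/3}W$ and $a/4$. The vacuum equations for \eqref{eq:metric} are \cite[(9a)--(9i)]{CGRS26}. In our variables they consist of the \emph{main equations}
\begin{subequations}\label{eq:main}
\begin{align}
YJ+X\im(\bar\Phi D_Y\Phi)&=0,\label{eq:EJ}\\
Y\log(N/YX)-XG(Y,Y)/YX&=0,\label{eq:EN}\\
YLX-NV&=0,\label{eq:EF}\\
\dd a(Y,L)+2NV_J&=0,\label{eq:Ea}\\
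X\,YLB+\tfrac12(YX\,LB+LX\,YB)+\tfrac13NV_B&=0,\label{eq:EB}\\
X\big(D_YD_L-\tfrac i2\dd a(Y,L)\big)\Phi+\tfrac12(YX\,D_L\Phi+LX\,D_Y\Phi)\qquad&\notag\\
-Xh(D_Y\Phi,D_L\Phi)\Phi+NM\Phi&=0,\label{eq:EPhi}
\end{align}
\end{subequations}
the two \emph{constraints}
\begin{equation}\label{eq:constraints}
LJ-X\im(\bar\Phi D_L\Phi)=0,\qquad (L-YF)(LX/N)+XG(L,L)/N=0,
\end{equation}
and the equation $E:=\p_u\p_v\log W+G(\p_u,\p_v)+WV_X=0$. The background \eqref{eq:bg} solves them with $J_0=\sqrt2$.

\begin{lemma}[Propagation of constraints]\label{lem:bianchi}
Suppose that $YX>0$, that \eqref{eq:main} holds, and that every integral curve of $Y$ meets $\Gamma=\{x=1\}$. Suppose that on $\Gamma$ the functions $X$ and $YX$ are constant, $F>0$, and
\begin{equation}\label{eq:supp}
TJ-X\im\big(\bar\Phi(D_L+FD_Y)\Phi\big)=0,\qquad T\log\frac FN+X\,\frac{G(L,L)-F^2G(Y,Y)}{F\,YX}=0.
\end{equation}
Then $\mathrm{Ric}(g)=0$.
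\end{lemma}
\begin{proof}
By \eqref{eq:EJ}, the first equation in \eqref{eq:supp} is the first constraint. Let $S$ be the left side of the second constraint, and let $\mathfrak m=LX\,YX/N$. Using $[Y,L]=(YF)Y$, \eqref{eq:EN} and \eqref{eq:EF}, we find
\begin{equation}\label{eq:mass}
L\mathfrak m=V\,LX+YX\,S-\frac{X\,YX}NG(L,L),\qquad Y\mathfrak m=V\,YX-\frac{X\,LX}NG(Y,Y).
\end{equation}
On $\Gamma$ we have $LX=F\,YX$, so the second equation in \eqref{eq:supp} says that $S=0$ there.

In double null coordinates put
\[
C_v=X_{vv}-X_v\p_v\log W+XG(\p_v,\p_v),\quad I_v=J_v-X\im(\bar\Phi D_v\Phi),\quad I_u=J_u+X\im(\bar\Phi D_u\Phi),
\]
and define $C_u$ like $C_v$. Differentiating and using \eqref{eq:EF}--\eqref{eq:EPhi} gives
\[
\p_uI_v=\p_vI_u,\qquad \p_uC_v=-X_vE-WV_JI_v,\qquad \p_vC_u=-X_uE-WV_JI_u.
\]
Equations \eqref{eq:EJ} and \eqref{eq:EN} say that $I_u=C_u=0$. Hence $E=0$. Then $I_v$, and in turn $C_v$, are constant in $u$, and both vanish on $\Gamma$.
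\end{proof}

\subsection{Function spaces}

Until Section \ref{sec:side} we work on $\{\tau\ge1,\ x\ge0\}$. We use the weights
\[
\omega=\frac\tau{r+\tau},\qquad \fa=\frac1{\rho\omega r^2},\qquad \fb=\frac{\rho\omega}r,\qquad\text{and note that}\quad 1\lesssim\omega r\lesssim\tau\rho .
\]
Let $\Diff^k$ be the $\A$-span of products of at most $k$ of the fields \eqref{eq:fields}. We have $T=\p_\tau$ and $Y=\p_x-H'\p_\tau$. On the background,
\begin{equation}\label{eq:sizes}
Y\in\fa\,\Diff^1,\qquad Y,D_Y\in(\rho r)^{-1}\Diff^1,\qquad L,D_L\in\rho r^{-1}\Diff^1 .
\end{equation}
As $x\to\infty$, $X_0\sim r^3$, $X_0'\sim N_0\sim F_0\sim r$ and $y=\sqrt{2x}+\mathrm{const}+O(r^{-1})$. For radiating fields we use the subspace
\[
\Ac=\{f\in\A:\ \p_xf\in\tau r^{-3}\A\}.
\]

We repeatedly use Borel summation. If the functions $f_n$ lie in one of our spaces, with weights $\tau^{-k_n}$ and $k_n\uparrow\infty$, then for $T_n\to\infty$ fast enough the sum $\sum\bar\chi(\tau/T_n)f_n$ is asymptotic to $\sum f_n$ in that space. Both series are understood with all seminorms.

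\section{The linearised operators and their models}\label{sec:map}

For the ansatz we fix the gauge $X=X_0(x)$ and write
\[
B=B_0+\psi,\quad N=N_0e^\beta,\quad F=F_0+m/X_0',\quad J=J_0+j,\quad a=a_0+\alpha\,\dd v .
\]
Let $\Xi=(\Phi,\psi,\beta,m,j,\alpha)$. Let $\mathcal E(\Xi)$ be the collection of left sides of \eqref{eq:main} and of \eqref{eq:supp}, the latter restricted to $\Gamma$. Let $\mathcal L$ be the linearisation of $\mathcal E$ at $0$. In this section all coefficients are evaluated on the background. Put
\[
\mu_0=F_0X_0',\qquad K=\frac{X_0B_0'}{X_0'}=\frac4{3(3R^2+1)} .
\]
From \eqref{eq:bg},
\begin{equation}\label{eq:bgid}
\begin{gathered}
NV=\mu_0',\qquad NV_B=-3(\mu_0K)'=\sqrt2\Big(\frac2{R^2}-\frac{8R}{(R^2+1)^2}\Big),\qquad NV_J=-\frac{q'}2,\\
NV_{BB}=-\sqrt2\Big(6+\frac8{R^2}+\frac{16R}{(R^2+1)^2}\Big),\qquad NM=-\frac q{\sqrt2}.
\end{gathered}
\end{equation}
The system $\mathcal L\Xi=(s_J,s_N,s_F,s_a,s_B,s_\Phi,t_J,t_F)$ reads
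\begin{equation}\label{eq:lin}
\begin{gathered}
Yj=s_J,\qquad Y\beta-3KY\psi=s_N,\qquad Ym-N(V\beta+V_B\psi+V_Jj)=s_F,\\
Y\alpha+2N(V_J\beta+V_{JB}\psi+V_{JJ}j)=s_a,\\
X_0YT\psi+\tfrac12X_0'T\psi+\sqrt2Y(x^2Y\psi)+Y(Km)+\tfrac13N(V_B\beta+V_{BB}\psi+V_{BJ}j)=s_B,\\
\sqrt2P_\Phi\Phi=s_\Phi,\qquad Tj|_\Gamma=t_J,\qquad T(m/\mu_0-\beta+3K\psi)|_\Gamma=t_F,
\end{gathered}
\end{equation}
where
\[
P_\Phi=2^{-3/2}\big(X_0(D_YD_T+D_TD_Y)+X_0'D_T\big)+D_Yx^2D_Y-q/2 .
\]
Introduce $\mathfrak n=m-\mu_0\beta+3\mu_0K\psi$. Given the equation for $\beta$, the identities \eqref{eq:bgid} show that the equations with sources $s_F,t_F,s_B$ are equivalent to
\begin{gather}
Y\mathfrak n=NV_Jj+s_F-\mu_0s_N,\qquad T\mathfrak n|_\Gamma=\mu_0t_F,\label{eq:n}\\
\sqrt2P_B\psi=s_B-Ks_F-K'\mathfrak n-N(KV_J+\tfrac13V_{BJ})j.\label{eq:master}
\end{gather}
Here
\[
P_B=2^{-3/2}(2X_0YT+X_0'T)+Yx^2Y-Q,\qquad \sqrt2Q=3\mu_0KK'-KNV_B-\tfrac13NV_{BB}.
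\]
Explicitly,
\[
Q=2+\frac8{3R^2}+\frac{16R}{3(R^2+1)^2}-K\Big(\frac2{R^2}-\frac{8R}{(R^2+1)^2}\Big)-\frac{16x^2}{(R^2+1)(3R^2+1)^2}.
\]
Since $K\le1/3$ and the last term is at most $1$ in modulus,
\begin{equation}\label{eq:Q}
Q\ge1,\qquad Q(0)=6,\qquad Q=2+O(x^{-2})\quad(x\to\infty).
\end{equation}

The models at $\mathcal F$ and $i^+$ all have the form
\begin{equation}\label{eq:P0}
P_0=\p_\tau\p_z+(z\p_z-\lambda_+)(z\p_z-\lambda_-),\qquad\re(\lambda_++\lambda_-)=-1 .
\end{equation}

\begin{lemma}[Model operators]\label{lem:models}
Let $P\in\{P_B,P_\Phi\}$, and let $\hat P$ be obtained from $P$ by setting $\p_\tau=0$. Put $\delta=\sqrt{15}/2$.
\begin{enumerate}
\item[$(\mathcal K)$] With $\vartheta'=q\big((2F_0)^{-1}-H'\big)$, normalised by $\vartheta=2\log x+O(x)$ at $x=0$,
\[
\hat P_B=\p_xx^2\p_x-Q,\qquad \hat P_\Phi=e^{-i\vartheta}\big(\p_xx^2\p_x+2x+4\big)e^{i\vartheta}.
\]
The difference $P-\hat P$ is a first order operator composed with $\p_\tau$. It equals $\pm2^{-1/2}X_0^{1/2}\p_xX_0^{1/2}\p_\tau$ on $x\le2$ and on $x\ge4$ respectively.
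\item[$(\mathcal F)$] On $x\le2$, with $z=x$, we have $P-P_0\in\rho\,\Diff^2$. Here $(\lambda_+,\lambda_-)=(2,-3)$ for $P_B$, and $\lambda_\pm=-\frac12-2i\pm i\delta$ for $P_\Phi$.
\item[$(i^+)$] On $x\ge4$, with $z=1/y$ and $(\lambda_+,\lambda_-)=(\frac52,-\frac72)$,
\[
P_B=\frac{X_0^{1/2}z^2}{\sqrt2F_0}\,(P_0+e)\,X_0^{1/2},\qquad e=e(x)\in r^{-1}\A .
\]
The prefactor has size $r^{-3/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $\nabla=D_Y+(2F_0)^{-1}D_T$ we have
\[
P_\Phi=\nabla x^2\nabla-\frac{X_0^2}{8x^2}D_T^2-\frac q2,\qquad\text{and}\qquad \frac{X_0^2q^2}{8x^2}-\frac q2=2x+4 .
\]
This gives $\hat P_\Phi$. The formula for $P-\hat P$ follows by inserting $H'=0$ or $H'=1/F_0$.

At $x=0$ we have $X_0=\sqrt2+O(x)$ and $q=4x+O(x^2)$. So the leading parts are $\p_\tau\p_x+\p_xx^2\p_x-6$ and $\p_\tau\p_x+\p_xx^2\p_x+4ix\p_x+2i$.

For $x\ge4$, the operator $\sqrt2F_0X_0^{-1/2}P_BX_0^{-1/2}$ equals $\p_y^2-\p_y\p_\tau$ minus the potential
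\[
X_0^{-1/2}\p_y^2X_0^{1/2}+\sqrt2F_0Q/X_0=(\tfrac34+8)y^{-2}+O(y^{-3}).\qedhere
\]
\end{proof}

\begin{lemma}[Outgoing solution]\label{lem:out}
There is a nowhere vanishing solution $\phi_{\rm out}(x)$ of $\hat P_\Phi\phi_{\rm out}=0$ with
\[
\phi_{\rm out}=x^{\lambda_-}+\varkappa x^{\lambda_+}+O(x^{1/2})\quad(x\to0),\qquad \phi_{\rm out}=c\,x^{-3/4}+O(x^{-5/4})\quad(x\to\infty).
\]
Here $c\ne0$ and $|\varkappa|=e^{-2\pi\delta}$. The remainder bounds are stable under $x\p_x$.
\end{lemma}
\begin{proof}
The equation $(x^2f')'+(2x+4)f=0$ is Bessel's equation of order $2i\delta$ for $x^{1/2}f$, in the variable $\sqrt{8x}$. Take $\phi_{\rm out}$ proportional to $e^{-i\vartheta}x^{-1/2}H^{(2)}_{2i\delta}(\sqrt{8x})$.

At infinity $\vartheta=-\sqrt{8x}+\mathrm{const}+O(x^{-1/2})$, which cancels the oscillation of the Hankel function. At zero we use that $H^{(2)}_{2i\delta}$ is a multiple of $J_{-2i\delta}-e^{-2\pi\delta}J_{2i\delta}$, and that $|\Gamma(1+2i\delta)|=|\Gamma(1-2i\delta)|$ \cite[\S10.4, 10.7, 10.17]{DLMF}. The real and imaginary parts of $e^{i\vartheta}\phi_{\rm out}$ are independent solutions of a real equation, so they have no common zero.
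\end{proof}

\section{Ansatz}\label{sec:ansatz}

For $c\in\mathbb R$, let $\X^c$ be the space of $\Xi$ with
\begin{gather*}
\Phi\in\tau^{-3/2-c}\rho^{-1/2}r^{-3/2}\Ac,\qquad \psi\in\tau^{-2-c}r^{-3/2}\Ac,\\
\beta\in\tau^{-2-c}\rho^{-1}r^{-2}\A,\qquad m,j\in\tau^{-2-c}\A,\qquad\alpha\in\tau^{-2-c}r^{-2}\A .
\end{gather*}
Let $\Y^c$ be the space of sources with
\begin{gather*}
s_\Phi\in\tau^{-3/2-c}\rho^{-1/2}r^{-3/2}\A,\qquad s_B\in\tau^{-2-c}r^{-3/2}\A,\qquad t_J,t_F\in\tau^{-3-c}\A,\\
s_J,\quad \rho r^2s_N,\quad \rho^{-1}s_F,\quad r^2s_a\ \in\ \fa\,\tau^{-2-c}\A .
\end{gather*}
By \eqref{eq:sizes} and Lemma \ref{lem:models}, $\mathcal L$ maps $\X^c$ to $\Y^{c-1}$. The condition defining $\Ac$ is what controls the terms containing $X_0^{1/2}\p_xX_0^{1/2}$ at infinity. The aim of this section is the following.

\begin{theorem}[Ansatz]\label{thm:ansatz}
There is a function $\Phi_1\in\tau^{-2}\rho^{-1/2}r^{-3/2}\Ac$ with
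\begin{equation}\label{eq:seed}
|\p_x^k\Phi_1(\tau,0)|\sim_k\tau^{k-3/2}\qquad\text{for all $k\ge0$ and $\tau\gg_k1$},
\end{equation}
such that for all small $\eps$ there is $\Xi^\eps\in\eps(\Phi_1,0,\dots,0)+\eps^2\X^{3/4}$ with $\mathcal E(\Xi^\eps)\in\eps\Y^\infty$.
\end{theorem}

\subsection{Solvability of the scale invariant models}

We treat the three operators $P_0$ of Lemma \ref{lem:models} together, on $\{\tau\ge1,z\ge0\}$. Let $\Ss^{p,l}$ consist of the smooth functions with
\[
\big|(\tau\p_\tau)^i\big((z+\tau^{-1})\p_z\big)^kf\big|\lesssim_{i,k}\tau^{-p}(1+\tau z)^l .
\]
Let $\Sc^{p,l}$ be defined in the same way on $z>0$, with $z\p_z$ in place of $(z+\tau^{-1})\p_z$. Put $\lambda=\re\lambda_+$. In the two \emph{real cases} set $l_0=-1$ and $\varkappa=0$. In the \emph{complex case} set $l_0=-3/2$ and take $\varkappa$ from Lemma \ref{lem:out}.

\begin{lemma}[Expansion]\label{lem:exp}
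Let $\phi\in\Ss^{p,l}$ for some $l$, and suppose $P_0\phi\in\Ss^{p,l_0}$. Then there are $\phi_\pm(\tau)\in\tau^{\lambda-p}\A$, with $\phi_-:=0$ in the real cases, such that
\[
\phi-\bar\chi(\tau z)\big(\phi_+z^{\lambda_+}+\phi_-z^{\lambda_-}\big)\in\Ss^{p,\lambda-1}.
\]
In the real cases, $\phi_+=0$ implies $\phi\in\Ss^{p,-1}$. The same holds for $\Sc$.
\end{lemma}
\begin{proof}
On $\tau z\ge1$ use the coordinates $(\tau,w=\tau z)$. The equation becomes
\[
(w\p_w-\lambda_+)(w\p_w-\lambda_-)\phi=P_0\phi-\p_\tau\p_z\phi\in\Ss^{p,\max(l-1,l_0)},
\]
and the left side commutes with $\tau\p_\tau|_w$ and $w\p_w$. Integrate from $w=1$. Provided the new exponent $\max(l-1,l_0)$ differs from $\re\lambda_\pm$, this replaces $l$ by it, up to terms $w^{\lambda_\pm}$ for those roots whose real part exceeds it.

Start with $l\in\lambda+\frac12+\mathbb N$ and iterate until $\phi\in\Ss^{p,\lambda}$. One more step gives the expansion. In the real cases with $\phi_+=0$ we continue down to $l=-1$, which lies above $\lambda_-$.
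\end{proof}

We write $\mathcal B\phi=\phi_+-\varkappa\phi_-$. In the complex case, $\mathcal B\phi=0$ is the condition for $\phi$ to match a multiple of $\phi_{\rm out}$.

\begin{lemma}[Homogeneous solutions]\label{lem:hom}
\leavevmode
\begin{enumerate}
\item Let $2p\notin\mathbb Z$ and $\eta(\tau)\in\tau^{\lambda-p}\A$. There is $\phi\in\Ss^{p,\lambda}$ with $P_0\phi=0$ and $\mathcal B\phi=\eta$.
\item In the complex case there is $E_0\in\Ss^{1/2,-1/2}$ with $P_0E_0=0$ and $\mathcal BE_0=0$. Its derivative $E_{-1}=\p_\tau E_0\in\Ss^{3/2,-1/2}$ satisfies $|\p_z^kE_{-1}(\tau,0)|\sim_k\tau^{k-3/2}$ for all $k\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1, the symbol:} Let $\mathsf U(\zeta)=U(-\lambda_+,1+\lambda_--\lambda_+,\zeta)$ be Tricomi's confluent hypergeometric function. Then $z^{\lambda_+}\mathsf U(s/z)$ is annihilated by $P_0$ with $\p_\tau$ replaced by $s$. By \cite[\S13.2, 13.7]{DLMF}, in the sector $|\arg\zeta|\le3\pi/4$,
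\[
\mathsf U\simeq\zeta^{\lambda_+}\sum_k\frac{(-\lambda_+)_k(-\lambda_-)_k}{k!}(-\zeta)^{-k}\quad(\zeta\to\infty),\qquad
\mathsf U=c_++c_-\zeta^{2i\delta}+O(\zeta)\quad(\zeta\to0).
\]
Both expansions may be differentiated. Here $c_\pm=\Gamma(\lambda_\pm-\lambda_\mp)/\Gamma(-\lambda_\mp)$, except that $c_-:=0$ in the real cases.

Put $\theta=\varkappa c_-/c_+$. Since $|\Gamma(\frac12+it)|^2=\pi/\cosh\pi t$, in the complex case
\[
|c_-/c_+|^2=\frac{\cosh\pi(2-\delta)}{\cosh\pi(2+\delta)}<1 .
\]
So $|\theta|\le e^{-2\pi\delta}$, and $|\theta s^{2i\delta}|\le e^{-\pi\delta/2}<1$ in the sector. Define
\[
\Sigma(s,z)=\frac{z^{\lambda_+}\mathsf U(s/z)}{c_+(1-\theta s^{2i\delta})}.
\]
It is holomorphic in $s$, smooth in $z\ge0$, and satisfies $|\p_z^k\Sigma|\lesssim(z+|s|)^{\lambda-k}$. For $z\ge1$,
\begin{equation}\label{eq:Sigma}
\Sigma=\Sigma_+(s)z^{\lambda_+}+\Sigma_-(s)z^{\lambda_-}+O\big(z^{\lambda-1}(|s|+|s|^3)\big),\qquad\Sigma_+-\varkappa\Sigma_-=1 .
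\end{equation}

\emph{Step 2, the kernels:} For $n\in\mathbb Z$ and $\tau>0$ set
\[
E_n(\tau,z)=\frac1{2\pi i}\int e^{s\tau}s^{-n}\Sigma(s,z)\,\dd s .
\]
The contour is the boundary of $\{|s|\ge1/\tau,\ |\arg s|\le3\pi/4\}$, oriented upwards. Then $P_0E_n=0$, $\p_\tau E_n=E_{n-1}$, and
\begin{equation}\label{eq:kernel}
|\p_z^kE_n|\lesssim\tau^{n-1}(z+\tau^{-1})^{\lambda-k}.
\end{equation}
By \eqref{eq:Sigma}, $\mathcal BE_n=\tau^{n-1}/\Gamma(n)$. This vanishes for $n\le0$.

\emph{Step 3, proof of 1:} Fix an integer $n>p-\lambda$. Since $\lambda-p\notin\mathbb Z$, the function $\eta$ has an $n$-fold antiderivative $\tilde\eta\in\tau^{n+\lambda-p}\A$: at each stage we integrate from $\infty$ if possible, and from $1$ otherwise. Extend $\tilde\eta$ smoothly, with support in $\tau\ge1/2$, and put
\[
\tilde\phi(\tau,z)=\int_0^\tau E_5(\tau',z)\tilde\eta(\tau-\tau')\,\dd\tau'=\tau\int_0^1E_5(t\tau,z)\,\tilde\eta((1-t)\tau)\,\dd t .
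\]
For $n=5$ the right side of \eqref{eq:kernel} is increasing in $\tau$ and vanishes at $\tau=0$. Therefore $P_0\tilde\phi=0$, and the second formula gives $\tilde\phi\in\Ss^{p-n-5,\lambda}$. The contribution to $E_5$ of the remainder in \eqref{eq:Sigma} is $O(z^{\lambda-1})$, locally uniformly in $\tau\ge0$. Hence $\mathcal B\tilde\phi$ is the convolution of $\tau^4/4!$ with $\tilde\eta$. Take $\phi=\p_\tau^{n+5}\tilde\phi$.

\emph{Step 4, proof of 2:} Only the lower bound remains. Expand $(1-\theta s^{2i\delta})^{-1}$ in a geometric series and apply Hankel's formula. With $t_l=2-\delta-2l\delta$,
\[
\p_z^kE_{-1}(\tau,0)=\frac{(-1)^k(-\lambda_+)_k(-\lambda_-)_k}{c_+}\,\tau^{k-3/2}\sum_{l\ge0}\frac{\theta^l\,\tau^{it_l}}{\Gamma(k-\frac12+it_l)} .
\]
The prefactor is nonzero. We have $|t_l|\ge|t_0|$ and $\cosh\pi t_l\le e^{2\pi\delta l}\cosh\pi t_0$. By the recurrence for $\Gamma$, the modulus of the $l$-th term is at most $(1+4\delta l)e^{-\pi\delta l}$ times that of the term $l=0$. Since $\pi\delta>6$, these ratios sum to less than $1/10$ over $l\ge1$.
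\end{proof}

\begin{prop}[Inverse of $P_0$]\label{prop:model}
Let $p>0$, $2p\notin\mathbb Z$ and $f\in\Ss^{p,l_0}$. There is $\phi\in\Ss^{p,\lambda}$ with $\mathcal B\phi=0$, such that $P_0\phi-f$ lies in $\Ss^{p,l_0}$ and vanishes for $\tau\ge2$. In the real cases $\phi\in\Ss^{p,-1}$.

In the real cases the same holds with $\Sc$ in place of $\Ss$, and then also $\p_z\phi\in\Sc^{p-1,-2}$.
\end{prop}
\begin{proof}
\emph{Step 1, solving away at $z=0$:} Say that a function has order $k$ if it and all its $\tau\p_\tau$, $z\p_z$ derivatives are $O(\tau^{-p}(\tau z)^k)$. Let $f_k$ have order $k\in\mathbb N_0$. Integrate it in $\tau$, from $\infty$ if $k-p<-1$ and from $1$ otherwise, and then in $z$ from $0$. The result $\phi_{k+1}$ has order $k+1$, and so does $P_0\phi_{k+1}-f_k$.

Iterate, starting from $f$, and form the Borel sum $\phi^0=\sum_{k\ge1}\chi(T_k\tau z)\phi_k$. Then $f-P_0\phi^0$ has order $k$ for every $k$. If $f\in\Ss^{p,l_0}$, we apply the procedure term by term to its Taylor series at $z=0$. The $\phi_k$ are then monomials in $z$, so $\phi^0\in\Ss^{p,-\infty}$. If $f\in\Sc^{p,l_0}$, then $\phi^0$ has order $1$, which gives the bound on $\p_z\phi^0$.

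\emph{Step 2, flat sources:} Let $f^1=\bar\chi(\tau)(f-P_0\phi^0)$. Write
\[
P_0=(\p_\tau+z^2\p_z+\gamma z)\p_z+\lambda_+\lambda_-,\qquad \gamma=1-\lambda_+-\lambda_-,\quad\re\gamma=2 .
\]
Let $I$ invert the first summand. It integrates along $\dd z/\dd\tau=z^2$ from $\tau=1$, and then in $z$ from $0$. The function $u=\tau+1/z$ is constant along the first curves and decreasing in $z$. Suppose $|f^1|\le u^{-p}(\tau z)^k$ with $p\ge0$ and $k\ge1$. Then
\[
|\p_zIf^1|\le z^{-2}\int_0^zu^{-p}(\tau z')^k\,\dd z',\qquad\text{so}\qquad |If^1|\le\frac{u^{-p}(\tau z)^k}{k(k+1)} .
\]
As $|\lambda_+\lambda_-|\le35/4$, the series $\phi^1=\sum_{n\ge0}(-\lambda_+\lambda_-)^nI^{n+1}f^1$ converges in this norm for every $k\ge3$, and $P_0\phi^1=f^1$.

The operator $I$ commutes with $\p_\tau$ and $\tau\p_\tau-z\p_z$. By flatness,
\[
\p_\tau^i(\tau\p_\tau-z\p_z)^{i'}f^1=O\big(u^{-p-i}(\tau z)^k\big)\qquad\text{for all }i,i',k .
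\]
So $\phi^1$ obeys the same bounds for all $k\ge3$. It is therefore flat at $z=0$ and lies in $\Ss^{p,3}$.

\emph{Step 3, the boundary condition:} Lemma \ref{lem:exp} applies to $\phi^0+\phi^1$. Subtract the homogeneous solution with the same value of $\mathcal B$, given by Lemma \ref{lem:hom}, and apply Lemma \ref{lem:exp} again.
\end{proof}

\subsection{Solvability of the wave equations}

\begin{prop}[Inverse of $P_B$]\label{prop:B}
Let $1<k'<k$ and $f\in\tau^{-k}r^{-3/2}\A$. There is $\psi\in\tau^{-k'}r^{-3/2}\Ac$ with $P_B\psi-f\in\tau^{-\infty}r^{-3/2}\A$.
\end{prop}
\begin{proof}
Decreasing $k$ slightly, assume $2k\notin\mathbb Z$. By iteration and Borel summation, it suffices to find $\psi\in\tau^{-k}r^{-3/2}\Ac$ with error in $\tau^{-k-1}r^{-3/2}\A$.

\emph{Step 1, the face $\mathcal K$:} The operator $\hat P_B$ has regular singular points, with exponents $2,-3$ at $0$ and $1,-2$ at $\infty$. Let $f_0\sim x^2$ at $0$ and $f_\infty\sim x^{-2}$ at $\infty$ be elements of its kernel. They are independent by \eqref{eq:Q} and the maximum principle. Thus, for a suitable constant $c$,
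\[
\psi_{\mathcal K}=c\Big(f_\infty\int_0^xf_0f+f_0\int_x^\infty f_\infty f\Big)
\]
solves $\hat P_B\psi_{\mathcal K}=f$ for each $\tau$. It is $O(\tau^{-k}r^{-3/2})$, with all $\tau\p_\tau$ and $x\p_x$ derivatives. Hence $\bar\chi(\tau x)\chi(r/\tau)\psi_{\mathcal K}\in\tau^{-k}r^{-3/2}\Ac$. By Lemma \ref{lem:models}, subtracting its image under $P_B$ from $f$ leaves
\[
f_1\in\tau^{-k}r^{-3/2}\Big(\frac1{\tau\rho}+\frac r{r+\tau}\Big)\A .
\]
On compact subsets of $x>0$ this already has the required decay.

\emph{Step 2, the face $\mathcal F$:} We have $\chi(x)f_1\in\Ss^{k,-1}$. Let $\phi\in\Ss^{k,-1}$ be given by Proposition \ref{prop:model}, and add $\chi(x)\phi$. The error lies in $\rho\,\tau^{-k}(\tau\rho)^{-1}\A=\tau^{-k-1}\A$ and is supported in $x\le2$.

\emph{Step 3, the face $i^+$:} Divide $\bar\chi(x/4)f_1$ by the prefactor in Lemma \ref{lem:models}$(i^+)$. This gives an element of $\Sc^{k,-1}$ in the variable $z=1/y$. Let $\phi$ be given by Proposition \ref{prop:model}, and add $\bar\chi(x/4)X_0^{-1/2}\phi$. The bound on $\p_z\phi$ puts this function in $\tau^{-k}r^{-3/2}\Ac$. The error is admissible because $z(1+\tau z)^{-1}\le\tau^{-1}$.
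\end{proof}

\begin{prop}[Inverse of $P_\Phi$]\label{prop:Phi}
\leavevmode
\begin{enumerate}
\item Let $1<k'<k$ and $f\in\tau^{-k}\rho^{-1/2}r^{-3/2}\A$. There is $\Phi\in\tau^{-k'}\rho^{-1/2}r^{-3/2}\Ac$ with $P_\Phi\Phi-f\in\tau^{-\infty}r^{-3/2}\A$.
\item There is $\Phi_1\in\tau^{-2}\rho^{-1/2}r^{-3/2}\Ac$ with $P_\Phi\Phi_1\in\tau^{-\infty}r^{-3/2}\A$ which satisfies \eqref{eq:seed}.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1, gluing:} Suppose $\phi\in\Ss^{k-1/2,-1/2}$, $P_0\phi\in\Ss^{k-1/2,-3/2}$ and $\mathcal B\phi=0$. Put $\phi_*=x^{\lambda_-}+\varkappa x^{\lambda_+}$. By Lemma \ref{lem:exp},
\[
\phi=\phi_-\bar\chi(\tau x)\phi_*+\tilde\phi,\qquad\phi_-\in\tau^{-k}\A,\quad\tilde\phi\in\Ss^{k-1/2,-3/2}.
\]
Define
\[
\mathcal G\phi=\phi_-\bar\chi(\tau x)\phi_{\rm out}+\chi(x)\tilde\phi\in\tau^{-k}\rho^{-1/2}r^{-3/2}\Ac .
\]
We claim that
\begin{equation}\label{eq:glue}
P_\Phi\mathcal G\phi-\chi(x)P_0\phi\in\tau^{-k-1}\rho^{-1/2}r^{-3/2}\A .
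\end{equation}
The contribution of $\tilde\phi$ is admissible by Lemma \ref{lem:models}$(\mathcal F)$. So is that of $\phi_-$ on $1\le\tau x\le2$, where in addition $\phi_{\rm out}-\phi_*=O(x^{1/2})$. On $\tau x\ge2$ both $\phi_{\rm out}$ and $\phi_*$ solve the respective stationary equations. For $x\le1$ this leaves
\[
\p_\tau\phi_-\cdot\big(2^{-1/2}X_0^{1/2}\p_x(X_0^{1/2}\phi_{\rm out})-\p_x\phi_*\big)=O(\tau^{-k-1}x^{-1/2}).
\]
For $x\ge1$ the remaining terms contain derivatives of $\phi_-$, and $X_0^{1/2}\p_x(X_0^{1/2}\phi_{\rm out})=O(r^{-3/2})$. This proves \eqref{eq:glue}.

\emph{Step 2, the face $\mathcal K$:} Given $f$ as in 1, solve $\hat P_\Phi(\phi_{\rm out}w)=f$ by
\[
w(\tau,x)=\int_x^\infty\frac{e^{-2i\vartheta(x_1)}}{x_1^2\,\phi_{\rm out}(x_1)^2}\int_{x_1}^\infty e^{2i\vartheta}\phi_{\rm out}f\,\dd x_2\,\dd x_1 .
\]
For large $x$ we have $|\vartheta'|\sim x^{-1/2}$, and $\phi_{\rm out}f$ is a symbol of order $-3/2$ in $x$. Repeated integration by parts shows that the inner integral is $e^{2i\vartheta}$ times a symbol of order $-1$. So $w=O(\tau^{-k}x^{-1/2})$. For small $x$ we have $|\phi_{\rm out}|\sim x^{-1/2}$, so $w=O(\tau^{-k}\log^2x)$. These bounds are stable under $\tau\p_\tau$ and $x\p_x$.

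Fix $k''<k$ close to $k$, with $2k''\notin\mathbb Z$. Then $\bar\chi(\tau x)\phi_{\rm out}w\in\tau^{-k''}\rho^{-1/2}r^{-3/2}\Ac$. By Lemma \ref{lem:models}, it leaves an error
\[
f_1\in(\tau\rho)^{-1}\tau^{-k''}\rho^{-1/2}r^{-3/2}\A .
\]

\emph{Step 3, iteration:} Apply Proposition \ref{prop:model} to $\chi(2x)f_1\in\Ss^{k''-1/2,-3/2}$, and add $\mathcal G$ of the solution. By \eqref{eq:glue}, the new error lies in $\tau^{-k''-1}\rho^{-1/2}r^{-3/2}\A$. Iteration and Borel summation prove 1.

For 2, start from $\mathcal GE_{-1}$, which equals $E_{-1}$ near $x=0$. By \eqref{eq:glue} with $k=2$, and by 1, we can correct it by an element of $\tau^{-5/2}\rho^{-1/2}r^{-3/2}\Ac$. The correction contributes only $O(\tau^{k-2})$ to the $k$-th derivative at $x=0$. Now use Lemma \ref{lem:hom}.
\end{proof}

\subsection{Solvability of the linearised system}

\begin{lemma}[Transport]\label{lem:transport}
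Let $1<k'<k$, $i\in\{0,1\}$, $l\in\{0,2\}$ and $f\in\fa\,\tau^{-k}\rho^{-i}r^{-l}\A$. There is $\phi\in\tau^{-k'}\rho^{-i}r^{-l}\A$ with $Y\phi=f$. If $l=0$, we may prescribe $\phi|_\Gamma\in\tau^{-k'}\A$ freely.
\end{lemma}
\begin{proof}
Integrate from $\Gamma$ at constant $v$. On $x\le4$ the claim follows from $\int_x^1\rho^{-1-i}\lesssim\rho^{-i}\log2\tau$.

On $x\ge4$ we have $v=\tau+y$, and the equation is
\[
(\p_y-\p_\tau)\phi=F_0f\in(y^{-1}+\tau^{-1})\tau^{-k}y^{-l}\A .
\]
For $l=0$, split the integral at $y=v/2$; this gives $\phi=O(\tau^{-k}\log2\tau)$. For $l=2$, subtract a function of $v$ so that $\phi=0$ on $\{y=\tau\}$ for large $v$. Integrating from this curve gives $O(\tau^{-k}y^{-2})$ on both sides of it.

For derivatives, commute with $\p_\tau$ and $\tau\p_\tau+y\p_y$. These preserve the form of the equation, and each $\p_\tau$ gains a factor $\tau^{-1}$. The values of the commuted functions on the initial curves are determined by the equation and by tangential derivatives.
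\end{proof}

\begin{prop}\label{prop:linear}
Let $0<c'<c$ and $s\in\Y^c$. There is $\Xi\in\X^{c'}$ with $\mathcal L\Xi-s\in\Y^\infty$.
\end{prop}
\begin{proof}
Proposition \ref{prop:Phi} gives $\Phi$. We find the other components in the following order, each time with an arbitrarily small loss in $c$.

Determine $j|_\Gamma$ and $\mathfrak n|_\Gamma$ by integrating $t_J$ and $\mu_0t_F$ from $\tau=\infty$. Lemma \ref{lem:transport} gives $j$, and then $\mathfrak n$ from \eqref{eq:n}; here we use $NV_J\in r^{-6}\A$ and $\mu_0\in\rho^2r^2\A$. Since $K\in r^{-4}\A$, the right side of \eqref{eq:master} is an admissible source for Proposition \ref{prop:B}. We take for $\psi$ the real part of the solution. Lemma \ref{lem:transport} with $l=2$ then gives $\beta$ (with $i=1$) and $\alpha$ (with $i=0$). Finally $m=\mathfrak n+\mu_0\beta-3\mu_0K\psi$.
\end{proof}

\subsection{Nonlinear mapping}

\begin{lemma}\label{lem:nonlin}
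Let $n\ge2$ and $c_1,\dots,c_n>0$. The $n$-th derivative of $\mathcal E$ at $0$ maps $\X^{c_1}\times\dots\times\X^{c_n}$ boundedly to $\Y^{c_1+\dots+c_n}$. The same holds for the derivatives at any point of a bounded subset of $\X^{1/2}$ on which $F|_\Gamma$ stays positive and bounded below, uniformly on that subset.
\end{lemma}
\begin{proof}
In each estimate, $c$ denotes the sum of the indices of the factors present.

\emph{Potential terms:} The quantities $NV$, $NV_B$, $X_0NV_J$ and $NM$ are elements of $\A$ times smooth functions of $\beta,B,\Phi,J/X_0$. The perturbations of these four arguments lie in $\tau^{-1-c}r^{-3/2}\A$. So the nonlinear parts of $NV$, $NV_B$ and $X_0NV_J$ lie in $\tau^{-2-c}r^{-3}\A$, and $NM$ changes by an element of $\tau^{-c}\A$. This is sufficient in \eqref{eq:EF}--\eqref{eq:EPhi}.

\emph{Terms quadratic in the waves:} Both $\psi$ and $\Phi$ lie in $\tau^{-3/2-c}\rho^{-1/2}r^{-3/2}\A$. Since $\omega r\lesssim\tau\rho$, a product of two such functions lies in $\tau^{-2-c}(\omega r)^{-1}r^{-3}\A$. By \eqref{eq:sizes}, the nonlinear terms in \eqref{eq:EJ} and \eqref{eq:EN} multiply this weight by $r^3(\rho r)^{-1}$ and $r^2(\rho r)^{-2}$ respectively. The results are $\fa\tau^{-2-c}$ and $\fa\tau^{-2-c}\rho^{-1}r^{-2}$, as required. In the same way $Xh(D_Y\Phi,D_L\Phi)\in\tau^{-c}\A$.

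\emph{Quasilinear terms:} The operator $D_Y$ is not perturbed. Since $\tau\rho\gtrsim1$, the operator $D_L$ changes by
\[
(m/X_0')D_Y+i\alpha\in\tau^{-c}\rho r^{-2}\Diff^1 .
\]
Also $mD_Y$ and $X_0Y\alpha$ lie in $\tau^{-c}\Diff^1$. So the differential operators acting on $\psi$ and $\Phi$ in \eqref{eq:EB} and \eqref{eq:EPhi} change by elements of $\tau^{-c}\Diff^2$.

\emph{Equations on $\Gamma$:} There all components of $\Xi$ lie in $\tau^{-3/2-c}\A$, so products lie in $\tau^{-3-c}\A$.
\end{proof}

\subsection{Iteration scheme}

\begin{proof}[Proof of Theorem \ref{thm:ansatz}]
Let $\Xi_1=(\Phi_1,0,\dots,0)\in\X^{1/2}$, with $\Phi_1$ from Proposition \ref{prop:Phi}. We construct $\Xi_n\in\X^{(n+1)/4}$ such that every coefficient of the formal power series $\mathcal E(\sum\eps^n\Xi_n)$ lies in $\Y^\infty$.

The coefficient of $\eps^n$ is $\mathcal L\Xi_n$ plus multilinear expressions in $\Xi_{n_1},\dots,\Xi_{n_l}$, with $l\ge2$ and $\sum n_i=n$. By Lemma \ref{lem:nonlin}, these expressions lie in $\Y^{(n+2)/4}$. Proposition \ref{prop:linear} then gives $\Xi_n$. Put
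\[
\Xi^\eps=\eps\Xi_1+\sum_{n\ge2}\eps^n\bar\chi(\tau/T_n)\Xi_n ,
\]
with $T_n\to\infty$ fast enough, independently of $\eps$.

For each $k$, $\Xi^\eps$ differs from $\sum_{n\le k}\eps^n\Xi_n$ by an element of $\eps\X^{k/4}$. By Taylor's theorem and Lemma \ref{lem:nonlin}, $\mathcal E$ maps the partial sum into $\eps\Y^{k/4}$. Hence $\mathcal E(\Xi^\eps)\in\eps\Y^{k/4-1}$ for every $k$.
\end{proof}

\section{Sideways estimates}\label{sec:side}

From now on $F$ is the function given by the ansatz, and $L=T+FY$. These will not be corrected. All estimates are uniform for small $\eps$.

\subsection{The domain}

Extend $\Xi^\eps$ to $\{\tau x\ge-1/4\}$ by Seeley's extension \cite{See64} in the variable $\tau x$. This preserves the weighted spaces. We have $F=F_0+O(\eps^2\tau^{-11/4}r^{-1})$.

\begin{lemma}[Horizon]\label{lem:domain}
There is an integral curve $\hor=\{x=x_\hor(v),\ v\ge2\}$ of $L$, with $|x_\hor|\le\eps v^{-7/4}$, such that the following holds on the region $\D$ between $\hor$ and $C$. Every point of $\D\setminus\hor$ is joined to $\Gamma$ within $\D$ by an integral curve of $Y$ and by one of $L$. The latter continues to $r=\infty$. Moreover $\tau\ge3/2$ and $\mathcal E(\Xi^\eps)\in\eps\Y^\infty$ on $\D$.
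\end{lemma}
\begin{proof}
For $x\le1$ put $w=vx$. Along $L$,
\[
v\frac{\dd w}{\dd v}=w+\frac{\sqrt2}{X_0}w^2+O(\eps^2v^{-3/4}).
\]
So integral curves cross the two boundaries of the strip $|w|\le\eps v^{-3/4}$ only outwards, and transversally. Above the strip the right side is $\gtrsim w+w^2$, so the curve reaches $x=1$ in finite time. The sets of initial points on $\{v=2\}$ whose curves leave upwards, respectively downwards, are disjoint and open. Let $\hor$ start at the infimum of the first set. It then never leaves the strip.

For $x\ge1$ put $\hat u=v-y$. Then $\hat u\le\tau\lesssim\hat u$, and
\[
L\hat u=-m/\mu_0=O(\eps^2r^{-2}),\qquad Ly=1+O(\eps^2).
\]
So integral curves of $L$ reach infinity, and $\hat u$ changes by $O(\eps^2)$ along them.

Finally, all derivatives of the error are $O(\eps\tau^{-\infty})$ at $x=0$. On $\{\tau x\ge-1/4\}$ the error lies in $\eps\tau^C\A$ near $x=0$, for a fixed $C$. On $\D\cap\{x<0\}$ we have $|\tau x|\le\tau^{-3/4}$. Taylor's theorem in $\tau x$ gives the last claim.
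\end{proof}

Define
\[
\Lambda=v^{-3}(x+v^{-1})^{-1}\quad(x\le1),\qquad\Lambda=\hat u^{-3}\big((1+y)^{-1}+\hat u^{-1}\big)^{-1}\quad(x\ge1).
\]
Then $\tau^{-3}\lesssim\Lambda\lesssim\tau^{-2}$ on $\D$. The next lemma is where extremality enters this part of the proof.

\begin{lemma}[Weight]\label{lem:weight}
With the upper sign on $x\ge1$ and the lower sign on $x\le1$,
\[
\pm Y\log\Lambda\gtrsim\fa,\qquad\pm L\log\Lambda\gtrsim\fb .
\]
\end{lemma}
\begin{proof}
On $x\le1$ we have $-Y\log\Lambda=(x+v^{-1})^{-1}$. Using $x+v^{-1}\ge\frac3{4v}$ and $F\ge cx^2-O(\eps^2v^{-2})$, we get
\[
-L\log\Lambda=\frac3v+\frac{F-v^{-2}}{x+v^{-1}}\ge\frac1v+\frac{cx^2}{x+v^{-1}}\gtrsim\rho .
\]
On $x\ge1$ we have $F_0Y\log\Lambda=2\hat u^{-1}+(1+y)^{-1}$. The bounds on $L\hat u$ and $Ly$ give
\[
L\log\Lambda=(1+O(\eps^2))\frac{(1+y)^{-2}}{(1+y)^{-1}+\hat u^{-1}}\sim\frac\omega r.\qedhere
\]
\end{proof}

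We also record the following consequences of Theorem \ref{thm:ansatz}:
\begin{equation}\label{eq:cancel}
YF-L\log r,\quad L\log X_0-3L\log r,\quad L\log\rho,\quad L\log(\omega r),\quad a(L)\ \in\ \fb\A .
\end{equation}
On $x\le4$, each quantity appearing here is $O(\rho)$. On $x\ge4$, use $F_0'/F_0=r'/r+O(r^{-4})$, $L\tau=-m/\mu_0$ and $\fb\gtrsim r^{-2}$.

\subsection{Existence and regularity}

\begin{prop}\label{prop:side}
Consider a system for $U=(U',U'')$ on $\D$,
\begin{equation}\label{eq:abstract}
(Y+iA)U'=\fa\,\N'(\cdot,U),\qquad LU''=\fb\,\N''(\cdot,U),\qquad U|_\Gamma\in\eps\tau^{-\infty}\A ,
\end{equation}
where $A\in\tau\fa\A$ is a real diagonal matrix. Assume that $\N=(\N',\N'')$ is smooth for $|U|\le1$, and that
\begin{enumerate}
\item $\N(\cdot,0)\in\eps\tau^{-\infty}\A$;
\item $\p_U\N(\cdot,0)$ is bounded;
\item each derivative of $\N$ with respect to $U$ and the fields \eqref{eq:fields} is bounded by some power of $\tau$.
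\end{enumerate}
Then for small $\eps$ there is a solution $U\in\eps\tau^{-\infty}\A$. It is smooth up to $\hor$.
\end{prop}
\begin{proof}
\emph{Step 1, existence:} Work on one side of $\Gamma$, and integrate \eqref{eq:abstract} from $\Gamma$. The integrating factor due to $A$ has modulus one. By Lemma \ref{lem:weight}, $\Lambda$ increases along both characteristic segments ending at a point $P$, and
\[
\int\fa\,\Lambda^n,\ \int\fb\,\Lambda^n\le\frac Cn\Lambda(P)^n
\]
along the segments of $Y$ and $L$ respectively.

Let $|\p_U\N(\cdot,0)|\le C_0$. Fix $n\ge8CC_0$ so large that $\Lambda^n\p_U^2\N$ is bounded. For $\eta$ small, $|\p_U\N|\le2C_0$ on the set $\{|U|\le\eta\Lambda^n\}$. So for small $\eps$ the Picard map is a contraction on this set, in the norm $\sup\Lambda^{-n}|U|$.

For any $n'\ge n$, the bound $|\N(\cdot,U)|\le|\N(\cdot,0)|+2C_0|U|$ shows that the iterates are bounded by $C_{n'}\eps\Lambda^{n'}$. Hence $U=O(\eps\tau^{-\infty})$. Each point of $\D\setminus\hor$ depends only on a compact characteristic triangle, so $U$ is smooth there. It is smooth across the noncharacteristic curve $\Gamma$, where all its derivatives are determined by the equations and are $O(\eps\tau^{-\infty})$.

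\emph{Step 2, derivatives:} Put $\bY=\fa^{-1}Y$ and $\bL=r\rho^{-1}L$. Both lie in $\Diff^1$. Conversely, the fields \eqref{eq:fields} are combinations of $\bY$ and $\bL$ with coefficients in $\tau\A$. From $[Y,L]=(YF)Y$ and \eqref{eq:cancel},
\[
[Y,\bL]\in\fa(\A\bY+\A\bL),\qquad[L,\bY]=-(YF+L\log\fa)\bY\in\fb\A\bY .
\]

Suppose that all derivatives of $U$ of order less than $k$ in $\bY,\bL$ are $O(\eps\tau^{-\infty})$. By \eqref{eq:abstract}, the same then holds for derivatives of order $k$ of $U'$ which contain a factor $\bY$, and for those of $U''$ which contain a factor $\bL$. The two remaining derivatives satisfy
\[
|(Y+iA)\bL^kU'|\le C_k\fa\big(|\bL^kU'|+O(\eps\tau^{-\infty})\big),\qquad|L\bY^kU''|\le C_k\fb\big(|\bY^kU''|+O(\eps\tau^{-\infty})\big).
\]
Indeed, the top order coefficients come only from $\p_U\N$ and the commutators, and these are bounded. By Lemma \ref{lem:weight}, the Gr\"onwall factor between two points $P'$ and $P$ of a segment is at most $(\Lambda(P)/\Lambda(P'))^{C_k'}$. The data and sources are $O(\eps\Lambda^n)$ for every $n$. Taking $n>C_k'$ closes the induction.

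All derivatives of $U$ are now bounded for bounded $v$ near $\hor$, so $U$ extends smoothly to $\hor$.
\end{proof}

\section{The exact solution}\label{sec:exact}

\subsection{A first order system}

We keep $F$ fixed and now let $X$ vary. Write $\phi=(B,\Phi)$, and let $D$ act on $B$ as the ordinary derivative. The unknowns are $J$, $\alpha$, $\phi$ and
\[
\ell=\log X,\quad\nu=\log YX,\quad b=\log(N/YX),\quad\mu=LX,\quad\phi_Y=D_Y\phi,\quad\phi_L=D_L\phi .
\]
We treat these as independent, with $X=e^\ell$ and $N=e^{b+\nu}$. Put
\[
\mathcal W=-\frac{e^\nu\phi_L+\mu\phi_Y}{2X}-\frac NX\big(\tfrac13V_B,M\Phi\big)+h(\Phi_Y,\Phi_L)(0,\Phi),
\]
and consider
\begin{equation}\label{eq:first}
\begin{gathered}
Y\ell=e^{\nu-\ell},\qquad Yb=e^{\ell-\nu}G(\phi_Y,\phi_Y),\qquad Y\mu=NV,\qquad YJ=-X\im(\bar\Phi\Phi_Y),\\
Y\alpha=-q'-2NV_J,\qquad D_Y\phi=\phi_Y,\qquad D_Y\phi_L=\mathcal W-iNV_J(0,\Phi),\\
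L\nu=e^bV-YF,\qquad(D_L+YF)\phi_Y=\mathcal W+iNV_J(0,\Phi).
\end{gathered}
\end{equation}
We have $[D_Y,D_L]=(YF)D_Y+i\,\dd a(Y,L)$ and $\dd a(Y,L)=q'+Y\alpha$. Hence any solution of \eqref{eq:first} satisfies
\[
Y(LX-\mu)=0,\qquad D_Y(D_L\phi-\phi_L)=0 .
\]
If these two differences vanish on $\Gamma$, then \eqref{eq:first} implies \eqref{eq:main}.

We take the data on $\Gamma$ from the ansatz, except that we modify $J$ and $b$ so that \eqref{eq:supp} holds exactly. This amounts to integrating the errors in \eqref{eq:supp} from $\tau=\infty$, so the modifications lie in $\eps\tau^{-\infty}\A$. The relations $TX=\mu-Fe^\nu$ and $D_T\phi=\phi_L-F\phi_Y$ on $\Gamma$ are unaffected. So the two differences do vanish there.

Write each unknown as its value on the ansatz plus a weight times a component of $U$. The weights are
\[
\begin{array}{c|ccccccc|cc}
\text{unknown}&\ell&b&\mu&J&\alpha&\phi&\phi_L&\nu&\phi_Y\\\hline
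\text{weight}&\rho\omega&\omega&\rho\omega r^2&\rho(\omega r)^3&\fb&\omega^{3/2}&\rho\omega^{3/2}/r&1&\fa\,\omega^{3/2}
\end{array}
\]
The first seven components form $U'$ and the last two form $U''$.

\begin{lemma}\label{lem:verify}
In these variables, \eqref{eq:first} satisfies the hypotheses of Proposition \ref{prop:side}. The matrix $A$ equals $a(Y)=-qH'$ on the components $\Phi,\Phi_L$, and vanishes on the others.
\end{lemma}
\begin{proof}
For every weight $w$ we have $Y\log w\in\fa\A$. For the weight $w$ of $\phi_Y$, \eqref{eq:cancel} gives
\begin{equation}\label{eq:cancel2}
L\log w+YF+\tfrac12L\log X_0+ia(L)\in\fb\A .
\end{equation}
This accounts for the terms $(YF+\mu/2X+ia(L))\phi_Y$ in the last equation, with the coefficient evaluated on the ansatz.

To check hypothesis 2, linearise the remaining terms at the ansatz and replace each variation by its weight. The result must be bounded by $\fa$ times the weight of the unknown in a $Y$ equation, and by $\fb$ times that weight in an $L$ equation.

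\emph{The region $x\le1$:} Here $r,\omega\sim1$. The permitted sizes are $\rho^{-1}$ in the equations for $b$ and $\phi$, $\rho$ in the equation for $\nu$, and $1$ in the others. On the ansatz all unknowns are bounded, and $\Phi$, $\mu$, $V$, $V_B$ and the $\Phi$ derivative of $V$ are $O(\rho)$.

The only unbounded weight is $\rho^{-1}$, that of $\phi_Y$. Outside the equations for $b$ and $\phi$, it occurs multiplied by $\Phi$ or $\mu$. In the equation for $\nu$, the variations of $\ell$ and $J$ have weight $\rho$, while those of $b$ and $\phi$ have coefficients $O(\rho)$.

\emph{The region $x\ge1$:} Here $\rho\sim1$. On the ansatz $X\sim r^3$, $e^\nu\sim N\sim r$ and $|\mu|\lesssim r^2$, while $J,\phi,\phi_Y,\phi_L$ are bounded by their weights. The function $X^{1/3}V$ is smooth in $(B,\Phi,J/X)$, with vanishing gradient at the origin. The sizes in the equations for $\ell,b,\mu,J,\alpha,\phi,\nu$ are therefore
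\[
r^{-2}=\fa\omega,\qquad\fa\omega^2,\qquad1=\fa\,\omega r^2,\qquad\fa(\omega r)^3,\qquad r^{-3}\omega^3\le\fa\fb,\qquad\fa\,\omega^{3/2},\qquad\omega/r=\fb .
\]
All of these are permitted.

In the equations for $\phi_L$ and $\phi_Y$, every term has size at most $r^{-3}\omega^{3/2}=\fb\,\fa\,\omega^{3/2}$, apart from $\mu/2X$ times the variation of $\phi_Y$. That term has size $\fa\,\omega^{3/2}/r$. This is permitted in the equation for $\phi_L$, and it is covered by \eqref{eq:cancel2} in the equation for $\phi_Y$.

The same count applies to all higher derivatives once powers of $\tau$, and hence of $\rho$, are disregarded. This gives hypothesis 3.

For hypothesis 1, only the powers of $r$ need checking. The equations for $\ell$ and $\phi$ hold exactly on the ansatz. By the definition of $\Y^\infty$, the errors in the equations for $b,\mu,J,\alpha,\nu,\phi_L,\phi_Y$ lie in $\eps\tau^{-\infty}\A$ times
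\[
r^{-3},\qquad r^{-1},\qquad r^{-1},\qquad r^{-3},\qquad r^{-2},\qquad r^{-9/2},\qquad r^{-9/2}.
\]
Up to powers of $\tau$, the permitted sizes are $r^{-2}$, $1$, $r^{-1}$, $r^{-3}$, $r^{-2}$, $r^{-9/2}$, $r^{-9/2}$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence and decay:} Proposition \ref{prop:side} and Lemma \ref{lem:verify} give a solution of \eqref{eq:first} on $\D$. By Lemma \ref{lem:bianchi}, the corresponding metric solves \eqref{eq:EVE}. The bounds \eqref{eq:decay} follow from Theorem \ref{thm:ansatz}, the table of weights, and $U\in\eps\tau^{-\infty}\A$.

\emph{Extension across $\hor$:} Extend $\nu$ and $\phi_Y$ smoothly past $\hor$ along $\{v=2\}$. Solve \eqref{eq:first} with these data and with the values of the other seven unknowns on $\hor$. For each $v_1$, Picard iteration gives a solution for $2\le v\le v_1$ in a thin strip behind $\hor$: the $Y$ integrals are short, and the $L$ equations are controlled by Gr\"onwall's inequality.

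Transversal derivatives on the two sides of $\hor$ solve the same ordinary differential equations along $\hor$, with the same initial values. So the extension is smooth. Lemma \ref{lem:bianchi} applies to it as well.

\emph{Causal structure:} By Lemma \ref{lem:domain}, points of $\D\setminus\hor$ are causally connected to $r=\infty$. Future causal curves starting on or behind $\hor$ cannot enter $\D\setminus\hor$, because they project to causal curves of the quotient.

In double null coordinates $L\log|x_u|=YF$. On $\hor$ we have $YF=O(v^{-7/4})$, which is integrable. Hence $v$ is comparable to an affine parameter, and the generators are complete. On $x\ge1$, normalise $u=v$ on $\Gamma$. Then $L\log(|x_u|/F_0)=F_0Y(m/\mu_0)=O(r^{-2})$. So the quotient metric is $-\Omega^2\dd u\,\dd v$ with $\Omega^2\sim1$, and $u$ ranges over $[2,\infty)$. This gives the completeness of null infinity.

The Hawking mass is a constant multiple of $X^{2/3}-\frac49\mathfrak m$. We have $V=X^{-1/3}(\frac32+O(r^{-3}))$ and $G(L,L)=O(r^{-5})$. By \eqref{eq:mass}, the $L$ derivative of the Hawking mass is $O(r^{-2})$. Since $Lr\sim1$, it has a finite limit on each outgoing cone.

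\emph{Instability:} By Theorem \ref{thm:ansatz}, $\Phi-\eps\Phi_1\in\eps\tau^{-9/4}\rho^{-1/2}\A$ near $\hor$. Moreover $|vx_\hor|\le v^{-3/4}$. Therefore
\[
Y^k\Phi|_\hor=\eps\big(\p_x^k\Phi_1(v,0)+O(v^{k-7/4})\big),
\]
and \eqref{eq:seed} gives the first part of \eqref{eq:growth}.

Near $\hor$ we have $a(Y)=0$. So $Y$ is the null normal of the orbits within $\{v=\mathrm{const}\}$, and it commutes with the frame $e_i$ dual to $\sigma_i$. Let $\gamma$ be the matrix of the orbit metric in this frame. We have $\nabla_YY=\kappa Y$ with $\kappa=Y\log(X^{-2/3}N)$. The Riccati equation for the second fundamental form $\frac12Y\gamma$ gives
\[
\mathrm{Riem}(e_i,Y,e_j,Y)=\big(-\tfrac12Y^2\gamma+\tfrac14(Y\gamma)\gamma^{-1}(Y\gamma)+\tfrac12\kappa\,Y\gamma\big)_{ij}.
\]
By \eqref{eq:decay}, the quantities $Y\gamma$, $\kappa$, $Y^2X$, $Y^2B$ and $|\Phi||Y^2\Phi|$ are bounded on $\hor$. Hence the curvature tensor above equals
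\[
-\tfrac18X^{2/3}e^B\re\big(Y^2\bar\Phi\;\sigma_+^2\big)+O(1).
\]
Finally, $n=-(X/YX)Y$ and $X/YX\sim1$ on $\hor$. This proves the second part of \eqref{eq:growth}.

Since $Y^3\Phi=O(\eps v^{3/2})$, the same bounds hold for $0\le vx\le c'$ if $c'$ is small.
\end{proof}

\end{document}
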